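\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\bf Z}}
\newcommand{\R}{{\bf R}}
\newcommand{\F}{{\bf F}_2}
\newcommand{\para}[1]{\medbreak\noindent{\bf #1}}
\newcommand{\done}{\hfill$\diamondsuit$}

\begin{document}

\title{On the Rank of Hyperbolic Surface Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A method is given for generating the group of a Dehn filled $3$-manifold
by the fibre of a bundle structure which exists only in a double cover.
It yields, for every $g\geq 5$, closed hyperbolic $3$-manifolds which
fibre over the circle with fibre of genus $g$ and have rank $2g$ but
Heegaard genus $2g+1$.
\end{abstract}

\maketitle

\section*{Introduction}

A Heegaard splitting of genus $h$ supplies $h$ generators for the
fundamental group. We study the opposite passage, from generators to
splittings, for hyperbolic $3$-manifolds which fibre over the circle, and
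show that it is not always possible.

The question whether rank equals Heegaard genus goes back to
F.~Waldhausen [W2]. The ``two generator is tunnel one'' and ``meridional
generator'' conjectures are forms of it. These were taken up for satellite
knots by S.~Bleiler and A.~Jones [BJ], and M.~Boileau and R.~Weidmann [BW]
went on to describe the non-simple two-generator manifolds. In general the
answer to Waldhausen's question is no. Seifert fibred counterexamples are
due to M.~Boileau and H.~Zieschang [BZ], graph manifolds to Weidmann [We]
and to J.~Schultens and Weidmann [SW], and hyperbolic ones to T.~Li [L].
Li's manifolds are assembled from annulus sums and a complicated gluing,
and their genus is found by a long analysis of surfaces.

For hyperbolic surface bundles the known results all point the other way.
If the fibre is closed of genus $g$, then rank and genus are both $2g+1$
when the monodromy is a high power (J.~Souto [S]), when the manifold has
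large diameter and injectivity radius bounded below (I.~Biringer [Bi]),
and when the monodromy translates far in the curve complex (Biringer and
Souto [BS]). J.~Masters [M] has treated bundles with one-relator groups. In
a similar spirit, M.~Zevenbergen [Z] recently showed that rank equals genus
for all but finitely many closed arithmetic manifolds of each rank. We know
of no earlier hyperbolic bundle for which the two numbers differ.

Our main result, Theorem 3.1, provides such bundles, of arbitrarily large
volume, for every fibre genus $g\geq5$. It is deduced from Theorem 3.2,
which concerns Dehn filling. A generic filling of a hyperbolic manifold
preserves Heegaard genus ([MR], [RS], [FP]). We find that it need not
preserve rank: for our one-cusped manifolds the rank drops for two of the
three classes of slopes modulo two. The proofs do not use [L], and so also
give a short new disproof of the rank versus genus conjecture for
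hyperbolic manifolds.

The generators are found in a double cover. There we tilt a fibration,
without changing the genus of its fibre, until it is no longer preserved by
the covering involution. An algebraic observation, Proposition 2.2, then
shows that the tilted fibre alone generates the group of the filling. The
model for this step is the Seifert fibred example of [BZ], and the tilting
is that of W.~Thurston [T2] and D.~Fried [Fr]. The genus is bounded below
by the homology of a different filling.

We state plainly what is not achieved. Our examples are closed and Haken,
and their rank and genus differ by exactly one. We do not settle the two
conjectures of [BJ], nor Waldhausen's question for non-Haken manifolds.

Sections one and two collect what is needed from topology and from group
theory. The bundles are constructed, and their rank and genus computed, in
section three.

\section{Topological Background}

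\para{1.1.} Manifolds are compact, connected and orientable unless the
context says otherwise. Let $X$ be a $3$-manifold bounded by a single
torus. A Heegaard surface splits $X$ into a handlebody and a compression
body, and remains a Heegaard surface in every Dehn filling of $X$. If $X$
fibres over the circle, with fibre of genus $g$ having one boundary circle,
then $X$ has Heegaard genus at most $2g+1$. Indeed, take as tunnels $2g$
arcs which cut one fibre into a disc. What remains is the product of the
fibre with an interval, together with a single $1$-handle.

\para{1.2.} A {\it slope} is a primitive class $\alpha\in H_1(\partial X)$,
taken up to sign, and $X(\alpha)$ denotes the corresponding filling. A {\it
longitude} of $\alpha$ is a slope meeting $\alpha$ once. The {\it line} of
a slope $\beta$ is the set of slopes having $\beta$ as a longitude.

Suppose a knot with exterior $X$ and meridian $\mu$ lies on a two-sided
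surface $S$, and let $\lambda$ be the slope in which $S$ meets
$\partial X$. Then $X(\mu+n\lambda)$ is obtained by cutting the ambient
manifold along $S$ and regluing by the $n$th power of a Dehn twist about
the knot. If $S$ is a Heegaard surface, every $X(\mu+n\lambda)$ therefore
has a Heegaard surface of the same genus. If $S$ is a fibre, every
$X(\mu+n\lambda)$ is again a bundle with fibre $S$.

\para{1.3.} The {\it mapping torus} of a diffeomorphism $f$ of a closed
surface $\Sigma$ is
$$M_f=(\Sigma\times\R)/\langle\tau\rangle,\qquad
\tau(x,s)=(f^{-1}(x),\,s+1).$$
It carries the {\it suspension flow} $\partial/\partial s$.

Let $u$ be a smooth map from a closed $3$-manifold to a circle whose
derivative along a given flow is everywhere positive. Then $u$ is a bundle
projection, and the normal bundle of the flow restricts to the tangent
bundle of each fibre. The Euler characteristic of the fibre is thus the
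value of one fixed Euler class on the dual of $[u]$. In particular, for a
fixed flow, it depends linearly on the class $[u]\in H^1$; see [T2] and
[Fr]. If moreover $u$ maps some knot diffeomorphically onto the circle,
then the fibre is connected, and the exterior of the knot is a bundle whose
fibre is that of $u$ with a disc removed.

\para{1.4.} We use two theorems of Thurston [T1]. An irreducible manifold
with nonempty toral boundary is hyperbolic provided it is not Seifert
fibred and all its incompressible tori are boundary parallel. Filling some
cusps of a hyperbolic manifold along sufficiently long slopes gives a
hyperbolic manifold of nearly the same volume. We also use the theorem of
C.~Adams [A] that a hyperbolic manifold with $r$ cusps has volume at least
$r$ times that of a regular ideal tetrahedron.

The next result originates with Y.~Moriah and J.~H.~Rubinstein [MR]. The
form given here, with explicit constants, is due to D.~Futer and
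J.~Purcell. The length $\ell$ of a slope is measured on a fixed embedded
horospherical torus.

\para{1.5. Theorem [FP, Theorem 1.1].} {\it For each $h\geq1$ there is a
constant $C$ with the following property. Let $X$ be a one-cusped
hyperbolic manifold, let $\ell(\alpha)>C$, and let $S$ be a Heegaard
surface of genus $h$ for $X(\alpha)$. Then the core of the filling is
isotopic into $S$. If in addition every longitude of $\alpha$ has length
greater than $C$, then $S$ is isotopic to a Heegaard surface for $X$.}

\medskip
Twisting about curves on fibres is a familiar source of hyperbolic bundles;
see A.~Fathi [Fa]. We will need only the following elementary lemma, in
which $i$ denotes geometric intersection number.

\para{1.6. Lemma.} {\it Let $\gamma$ be an essential simple closed curve on
a closed surface $\Sigma$ of genus at least two, and let $B$ be the
exterior of $\gamma\times\{\frac12\}$ in $\Sigma\times[0,1]$.

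{\rm (a)} Every incompressible torus in $B$ is boundary parallel.

{\rm (b)} Let $Z\subset B$ be a properly embedded annulus, bounded by
essential curves in $\Sigma\times\{0,1\}$ and not parallel into
$\Sigma\times\{0,1\}$. Then both boundary curves are isotopic in $\Sigma$
to one curve $\zeta$. If $Z$ joins the two ends then $i(\zeta,\gamma)=0$.
Otherwise $\zeta$ is isotopic to $\gamma$.}

\para{1.7.} ({\it Proof of 1.6.}) We use the classification of
incompressible surfaces in products [W1]. Two vertical annuli, one on each
side of $\gamma$, cut $B$ into a copy of $T^2\times I$ and a product
$\Sigma'\times I$. No component of $\Sigma'$ is a disc or an annulus. Hence
an incompressible annulus in $\Sigma'\times I$ with boundary in the
vertical annuli is parallel into one of them. So an incompressible torus
can be moved off the vertical annuli. It cannot lie in a handlebody, so it
lies in $T^2\times I$. This proves (a).

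For (b), the annulus $Z$ is incompressible in $\Sigma\times[0,1]$. If it
joins the two ends, it is isotopic there to $\zeta\times[0,1]$. As it
misses $\gamma\times\{\frac12\}$, the curve $\gamma$ is homotopic off
$\zeta$. Otherwise $Z$ is parallel into one end through a solid torus,
which by hypothesis contains $\gamma\times\{\frac12\}$. Then $\gamma$ is
homotopic to a power of $\zeta$, and so is isotopic to $\zeta$. \done

\section{Algebraic Background}

\para{2.1.} The {\it rank} of a manifold is the least number of generators
of its fundamental group. For a closed manifold $M$, or one bounded by a
single torus,
$$\dim H_1(M;\F)\;\leq\;\hbox{rank}\;\leq\;\hbox{Heegaard genus}.$$
Call a diffeomorphism $f$ of a closed genus $g$ surface $\Sigma$ {\it even}
if it acts trivially on $H_1(\Sigma;\F)$. Even powers of Dehn twists are
even. If $f$ is even, then $H_1(M_f;\F)$ has dimension $2g+1$.

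The group $H_1(X(\alpha);\F)$ is the quotient of $H_1(X;\F)$ by the class
of $\alpha$. It therefore depends only on $\alpha$ modulo two, and its
dimension varies by at most one.

The generators for our examples come from the following proposition.

\para{2.2. Proposition.} {\it Let $\Gamma'$ be a subgroup of index two in a
group $\Gamma$, let $\alpha\in\Gamma-\Gamma'$, and let
$u\colon\Gamma'\to\Z$ be an epimorphism with kernel $F$. Suppose that for
some $y\in\Gamma'$ the integers
$$u(\alpha^2)\qquad\hbox{and}\qquad u(y)-u(\alpha y\alpha^{-1})$$
are relatively prime. Then $F$ maps onto the quotient $G$ of $\Gamma$ by
the normal closure of $\alpha$.}

\para{2.3.} ({\it Proof of 2.2.}) Since $\Gamma=\Gamma'\cup\alpha\Gamma'$,
the group $\Gamma'$ maps onto $G$. Hence the image $H$ of $F$ is normal in
$G$. The epimorphism $\Gamma'\to G/H$ kills $F$, so it is the composite of
$u$ with an epimorphism $\Z\to G/H$. Both $\alpha^2$ and
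$y\,(\alpha y\alpha^{-1})^{-1}$ lie in $\Gamma'$ and are trivial in $G$.
Thus the kernel of $\Z\to G/H$ contains two relatively prime integers, and
$H=G$. \done

\para{2.4.} Remark: Take $\Gamma$ to be the group of the mapping torus of
the elliptic involution of a punctured torus, and $\Gamma'$ that of its
double cover, the product of the punctured torus with a circle. The product
has many fibrations with punctured torus fibre. Proposition 2.2 then
recovers the fact that the Seifert manifolds of [BZ] with four exceptional
fibres are two-generator. Our task is to obtain such extra fibrations
without a product structure.

\section{The Bundles of Rank $2g$}

\para{3.1. Theorem.} {\it For every $g\geq5$ there are closed hyperbolic
$3$-manifolds, of arbitrarily large volume, which fibre over the circle
with fibre of genus $g$ and have rank $2g$ and Heegaard genus $2g+1$.}

\medskip
These manifolds are Dehn fillings of the manifolds in the next theorem.

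\para{3.2. Theorem.} {\it For every $g\geq5$ there are one-cusped
hyperbolic manifolds $X$, of arbitrarily large volume and with rank and
Heegaard genus $2g+1$, such that the following hold for a suitable basis
$\mu,\lambda$ of $H_1(\partial X)$.

{\rm (i)} The rank of $X(j\mu+n\lambda)$ is $2g$ when $n$ is odd and $2g+1$
when $n$ is even.

{\rm (ii)} The Heegaard genus of $X(\alpha)$ is $2g+1$ for all $\alpha$
outside a finite set of slopes and a finite set of lines.

{\rm (iii)} Every $X(\mu+n\lambda)$ fibres over the circle with fibre of
genus $g$. When $|n|$ is large its Heegaard genus is $2g+1$.}

\para{3.3. Corollary.} {\it On each closed surface of genus $g\geq5$ there
are a diffeomorphism $f$ and a Dehn twist $T$ such that, for all large $n$,
the mapping torus of $fT^n$ is hyperbolic of Heegaard genus $2g+1$, while
its rank alternates between $2g$ and $2g+1$.}

\para{3.4.} We begin with the surface. Fix $g\geq5$. Let $\Sigma$ be the
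double cover of the sphere branched over $2g+2$ points, and let $\iota$ be
the covering involution. It acts as $-1$ on $H_1(\Sigma)$. Enclose the
branch points in three disjoint discs, containing $4$, $4$ and $2g-6$ of
them. The preimages of these discs are connected surfaces $D_1$, $D_2$ and
$R$, of genus $1$, $1$ and $g-4$. Each has two boundary circles, which
$\iota$ exchanges. The rest of the sphere is a pair of pants. It lifts to
two pairs of pants $V^+$ and $V^-$, also exchanged by $\iota$. Set
$$a^\pm=R\cap V^\pm,\qquad b_i^\pm=D_i\cap V^\pm\quad(i=1,2).$$
Thicken these six circles to disjoint collars permuted by $\iota$, and keep
the names $D_1$, $D_2$, $R$, $V^\pm$ for the five complementary pieces.

Let $E\subset\operatorname{int}D_1$ be the preimage of a disc containing
three branch points. It is a one-holed torus. Choose simple closed curves
$e$ and $w$ in its interior which cross exactly once. Choose a thin annular
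neighbourhood $A$ of $e$, which $w$ crosses in one transverse arc. The
seven curves $a^\pm$, $b_i^\pm$, $e$ are essential and pairwise
non-isotopic, as they cut off no disc or annulus.

Let $f_0$ be a diffeomorphism of $\Sigma$ which equals $\iota$ outside $E$
and is the identity on $E$ away from a thin collar of $\partial E$. It
exists because $\iota$ rotates $\partial E$ by half a turn. We take the
collar disjoint from $A\cup w$. The map $f_0$ acts as $+1$ on $H_1(E)$ and
as $-1$ on the complementary summand of $H_1(\Sigma)$. So $f_0$ is even.

Define two connected subsurfaces of $\Sigma$:
\begin{align*}
U_1&=R\cup V^+\cup(\hbox{the collar of }a^+),\\
U_2&=(D_1-\operatorname{int}A)\cup D_2\cup V^-\cup
(\hbox{the collars of }b_1^-\hbox{ and }b_2^-).
\end{align*}
The complement of $U_1\cup U_2$ consists of four annuli, with cores $a^-$,
$b_1^+$, $b_2^+$ and $e$.

\para{3.5.} Choose curves $\gamma_1,\gamma_2$ which fill $U_1$ and curves
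$\gamma_3,\gamma_4$ which fill $U_2$, such that the five classes of
$\gamma_1,\dots,\gamma_4,w$ in $H_1(\Sigma;\F)$ are distinct. To do so,
start with a pair of curves crossing once in $R$ and another such pair in
$D_2$. Then replace one curve of each pair by its image under a high power
of a pseudo-Anosov map of $U_1$ or $U_2$, choosing the power to be even in
the sense of 2.1. By passing to geodesics one sees the following.

\smallskip\noindent
$(*)$ {\it An essential simple closed curve having intersection number zero
with each of $\gamma_1,\dots,\gamma_4$ is isotopic to $a^-$, $b_1^+$,
$b_2^+$ or $e$.}
\smallskip

Fix $l\geq1$. In $M_{f_0}$ place copies of the curves
$$\underbrace{\gamma_1,\gamma_2,\gamma_1,\gamma_2,\dots,\gamma_1,\gamma_2}
_{2l},\ \gamma_3,\ \gamma_4$$
on fibres at increasing levels $s$ between $0$ and $\frac12$, and place $w$
at level $\frac12$. Let $Y$ be the exterior of the resulting link of $2l+3$
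components.

\para{3.6. Proposition.} {\it The manifold $Y$ is hyperbolic.}

\para{3.7.} ({\it Proof of 3.6.}) The manifold $M_{f_0}$ is irreducible and
no component of the link lies in a ball, so $Y$ is irreducible. It has
boundary and contains a closed incompressible surface of genus $g$, so it
is not Seifert fibred. Suppose $T$ is an incompressible torus in $Y$ which
is not boundary parallel.

Cut $Y$ along one fibre between each two consecutive components of the
link. The resulting blocks are as in 1.6. Isotope $T$ to meet these fibres
in essential curves, and in as few as possible. By 1.6(a) the intersection
is not empty. So $T$ is a union of annuli to which 1.6(b) applies. As we
follow $T$ upward, the isotopy class of its curve of intersection is
unchanged, except that $f_0$ is applied whenever an integer level is
passed.

Suppose every annulus joins the two ends of its block. Then there is a
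curve $\zeta$ such that both $\zeta$ and $f_0(\zeta)$ have intersection
number zero with $\gamma_1,\dots,\gamma_4$ and $w$. By $(*)$, and because
$i(e,w)=1$, both are among $a^-,b_1^+,b_2^+$. But $f_0$ carries these three
curves to $a^+,b_1^-,b_2^-$, a contradiction.

So some annulus turns back. Then $T$ contains a chain of annuli which
starts with a local minimum, rises through some number of blocks, possibly
none, and ends with a local maximum. By 1.6(b), the curve of the chain
starts as the link component in the first block and ends as the link
component in the last. It has intersection number zero with the component
in every block between. Since $f_0$ is even, the first and last components
have the same class modulo two. They are therefore copies of the same one
of our five curves.

This curve is not $\gamma_1$ or $\gamma_3$. For the block immediately above
the start would contain $\gamma_2$ or $\gamma_4$ respectively, and the
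chain can neither end in that block nor pass through it. Looking at the
block immediately below the end shows in the same way that the curve is not
$\gamma_2$ or $\gamma_4$. If it is $w$, the chain passes through the blocks
of $\gamma_3$ and $\gamma_4$ as the curve $w$ just before it ends. Since
$w$ is disjoint from $U_1$, it then has intersection number zero with all
four $\gamma_i$. This contradicts $(*)$, as $i(e,w)=1$. The proposition
follows from 1.4. \done

\para{3.8.} Fill each cusp of $Y$ other than that of $w$ so as to insert
the $2m$th power of a Dehn twist, as in 1.2. Call the result $X$. By 1.4 we
may take $m$ so large that $X$ is hyperbolic, with volume close to that of
$Y$. By taking $l$ large we make this volume as large as we please.

The manifold $X$ is the exterior of $w\times\{\frac12\}$ in $M_f$, where
$$f=k\circ f_0$$
and $k$ is a product of even powers of Dehn twists supported in the
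interiors of $U_1$ and $U_2$. Note that $f$ is even, and is the identity
near $A$. Let $\mu$ be the meridian of $w\times\{\frac12\}$ and $\lambda$
the slope determined by its fibre. Thus $X(\mu)=M_f$.

Let $c\colon\Sigma\to\R/\Z$ be a smooth map which vanishes outside $A$ and
winds once, monotonically, across $A$. Then $c\circ f=c$, so the formula
$$\theta(x,s)=s+c(x)$$
defines a map $\theta\colon M_f\to\R/\Z$. Its derivative along the
suspension flow is $1$. A fibre of $\theta$ consists of a copy of
$\Sigma-\operatorname{int}A$ and an annulus, so it has Euler characteristic
$2-2g$.

Parametrize $w$ by $z\in\R/\Z$ so that $c(w(z))$ lifts to a nondecreasing
function $\bar c$ with $\bar c(z+1)=\bar c(z)+1$. For small $\epsilon>0$,
the knot
$$K=\bigl\{\bigl(w(z),\ \tfrac12+\epsilon(z-\bar c(z))\bigr)\bigr\}
\subset D_1\times(0,1)$$
is isotopic to $w\times\{\frac12\}$. Along $K$ we have
$\theta=\frac12+\epsilon z+(1-\epsilon)\bar c(z)$, so $\theta$ maps $K$
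diffeomorphically onto the circle. From now on we regard $X$ as the
exterior of $K$. By 1.3 it fibres, with fibre of genus $g$ having one
boundary circle. Orient $\lambda$ so that $\theta$ has degree $1$ on it.
Its degree on $\mu$ is $0$.

Let $M'\to M_f$ be the double cover pulled back by $\theta$ from
$\R/2\Z\to\R/\Z$, and let $\sigma$ be its covering involution. There is a
lift $\theta'\colon M'\to\R/2\Z$ with $\theta'\circ\sigma=\theta'+1$. The
preimage $K'$ of $K$ is a knot, which $\theta'$ maps diffeomorphically onto
$\R/2\Z$. Its exterior $X'$ doubly covers $X$. The key step is to tilt
$\theta'$.

\para{3.9. Proposition.} {\it There is a smooth map $Q\colon M'\to\R/2\Z$
such that

{\rm (a)} $Q\circ\sigma=-Q$, and $Q$ vanishes near $K'$;

{\rm (b)} on some loop in $X'$, the map $Q$ has degree one and $\theta'$
has degree zero;

{\rm (c)} the map $u=\theta'+Q$ makes $X'$ a bundle whose fibre has genus
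$g$ and one boundary circle.}

\para{3.10.} ({\it Proof of 3.9.}) We first construct a function on the
surface, then the map $Q$, and finally identify the fibre.

\para{3.10.1.} Let $W$ be the closure of $\Sigma-(D_1\cup D_2)$. Let
$\partial^+W$ be its two boundary circles on the side of $V^+$, and
$\partial^-W$ the other two. Define a real valued function $q$ on $W$ by
the first row of the table below, and set $\delta=(2-q\circ\iota)-q$.
$$
\begin{array}{c|ccccc}
 & \partial^+W & V^+ & R & V^- & \partial^-W\\ \hline
q & 0 & 2/3 & 2/3 & 2 & 2\\
2-q\circ\iota & 0 & 0 & 4/3 & 4/3 & 2\\
\delta & 0 & -2/3 & 2/3 & -2/3 & 0
\end{array}
$$
To define $q$ on the six collars, choose on their union an
$\iota$-invariant smooth function $\rho$ with values in $[0,1]$. It should
equal $1$ near the ends which adjoin $V^\pm$ and $0$ near the other ends.
On each collar let $q$ be the affine function of $\rho$ with the prescribed
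values at the two ends. Then $\delta$ is also affine in $\rho$ on each
collar. Hence $|\delta|\leq\frac23$ everywhere.

Reduce $q$ modulo $2$, and extend both $q$ and $\delta$ by zero over
$D_1\cup D_2$. This gives smooth maps $q\colon\Sigma\to\R/2\Z$ and
$\delta\colon\Sigma\to\R$. Since $f_0$ agrees with $\iota$ on $W$ and
preserves $D_1\cup D_2$, we have $-q\circ f_0=q+\delta$. Now $q$ is
constant on $U_1$, with value $\frac23$, and constant on $U_2$, with value
$0$. Therefore $q\circ k=q$, and
$$-q\circ f=q+\delta .$$

\para{3.10.2.} Let $\eta\colon[0,1]\to[0,1]$ be smooth, equal to $0$ near
$0$ and to $1$ near $1$, with $0\leq\eta'\leq\frac54$. Put
$$Q(x,s)=q(x)+\eta(s)\,\delta(x)\qquad(0\leq s\leq1).$$
By 3.10.1 we have $Q(x,1)=-Q(f(x),0)$. So $Q$ extends smoothly to
$\Sigma\times\R$ by the rule $Q\circ\tau=-Q$. The extension vanishes near
$A\times\R$ and satisfies
$$|\partial Q/\partial s|\leq\tfrac54\cdot\tfrac23=\tfrac56 .$$

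Outside $A$ we have $\theta=s$. Hence the part of $M'$ lying over the
complement of the mapping torus of $A$ is
$((\Sigma-A)\times\R)/\langle\tau^2\rangle$. On this part $\theta'=s$ and
$\sigma$ is induced by $\tau$. The map $Q$ descends to it, and extends by
zero to all of $M'$. It satisfies $Q\circ\sigma=-Q$, and it vanishes over
$D_1\times(0,1)$, which contains $K$. This proves (a).

For (b), take a loop in $\Sigma\times\{0\}$ which leaves $D_2$, crosses
$V^+$, $R$ and $V^-$ in turn, and closes up in $D_2$. It misses $A$ and
$K$. Along it $\theta$ is constant and $q$ increases by $2$. Its lift at
$s=0$ is the required loop.

\para{3.10.3.} Along the lifted suspension flow, each of $\theta'+Q$ and
$\theta'-Q$ has derivative at least $\frac16$. So both are fibrations of
$M'$. Their fibres are homeomorphic, because $\sigma$ carries one map to
the other up to a constant. Their cohomology classes add up to twice that
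of $\theta'$. By the linearity in 1.3, their fibres have the same Euler
characteristic as a fibre of $\theta'$. The latter projects
homeomorphically to a fibre of $\theta$, so this Euler characteristic is
$2-2g$.

Finally, $u=\theta'+Q$ agrees with $\theta'$ near $K'$, and so maps $K'$
diffeomorphically onto the circle. Statement (c) follows from 1.3. \done

\para{3.11. Proposition.} {\it If $n$ is odd, the group of
$X(j\mu+n\lambda)$ is generated by $2g$ elements.}

\para{3.12.} ({\it Proof of 3.11.}) Take basepoints on the boundary, and
let $\Gamma=\pi_1(X)$, $\Gamma'=\pi_1(X')$ and $\alpha=j\mu+n\lambda$. The
map $\theta$ has odd degree $n$ on $\alpha$, so $\alpha\notin\Gamma'$.
Write $u\colon\Gamma'\to\Z$ also for the epimorphism induced by the
fibration in 3.9(c). Its kernel $F$ is the group of the fibre, which is
free of rank $2g$.

Since $Q$ vanishes near $K'$, we have $u(\alpha^2)=n$. Let $y\in\Gamma'$
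represent the loop in 3.9(b), so that $u(y)=1$. Conjugation by $\alpha$
acts on $H_1(X')$ as $\sigma$ does, and $u\circ\sigma=\theta'-Q+1$. Hence
$u(\alpha y\alpha^{-1})=-1$. The two integers in 2.2 are thus $n$ and $2$,
which are relatively prime. So $F$ maps onto $\pi_1(X(\alpha))$. \done

\medskip
It remains to show that these $2g$ generators cannot be matched by a
Heegaard splitting. Let $C$ be the constant of 1.5 for $h=2g$.

\para{3.13. Proposition.} {\it Suppose that $\ell(\alpha)>C$ and that
$X(\alpha)$ has Heegaard genus at most $2g$. Then $\alpha$ has a longitude
$\beta$ with $\ell(\beta)\leq C$ and $\beta\equiv\mu$ modulo two.}

\para{3.14.} ({\it Proof of 3.13.}) As $f$ is even, $H_1(X(\mu);\F)$ has
dimension $2g+1$. By 2.1, neither $X$ nor any filling of $X$ along a slope
congruent to $\mu$ modulo two has a Heegaard surface of genus $2g$.

Stabilizing if necessary, let $S$ be a Heegaard surface of genus $2g$ for
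$X(\alpha)$. By 1.5 we may assume that the core of the filling lies on $S$.
The surface $S$ then determines a longitude $\beta$ of $\alpha$. By 1.2,
every manifold $X(\alpha+t\beta)$, $t\in\Z$, has a Heegaard surface of
genus $2g$. In particular neither $\alpha$ nor $\alpha+\beta$ is congruent
to $\mu$. Since $\alpha,\beta$ is a basis of $H_1(\partial X)$, it follows
that $\beta\equiv\mu$.

Suppose $\ell(\beta)>C$. Choose $t$ so large that $\alpha_t=\alpha+t\beta$
has length greater than $C+\ell(\beta)$. The longitudes of $\alpha_t$ are
the slopes $\beta+r\alpha_t$ with $r\in\Z$, and all of them have length
greater than $C$. Applying 1.5 to $X(\alpha_t)$ gives a Heegaard surface of
genus $2g$ for $X$, a contradiction. \done

\para{3.15.} ({\it Proof of 3.2.}) By 3.8 and 1.1, the manifold $X$ and all
its fillings have Heegaard genus at most $2g+1$. Since $H_1(X(\mu);\F)$ has
dimension $2g+1$, so does $H_1(X;\F)$. Hence $X$ has rank and genus $2g+1$.

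If $n$ is even, then the slope $j\mu+n\lambda$ is congruent to $\mu$, and
the filling has rank $2g+1$ by 2.1. If $n$ is odd, the rank is at least
$2g$ by 2.1 and at most $2g$ by 3.11. This proves (i). Only finitely many
slopes have length at most $C$, so (ii) follows from 3.13.

By 1.2, the manifold $X(\mu+n\lambda)$ is the mapping torus of $fT^n$,
where $T$ is a Dehn twist about $w$. The longitudes of
$\alpha=\mu+n\lambda$ are the slopes $\lambda+r\alpha$ with $r\in\Z$. For
$r=0$ this is not congruent to $\mu$. For $r\neq0$ its length is at least
$\ell(\alpha)-\ell(\lambda)$, which exceeds $C$ when $|n|$ is large. So
(iii) follows from 3.13. \done

\para{3.16.} ({\it Proof of 3.1 and 3.3.}) For large $n$ the manifold
$X(\mu+n\lambda)$ is hyperbolic by 1.4, with volume close to that of $X$.
By 3.2 it is a bundle with fibre of genus $g$ and has Heegaard genus
$2g+1$. Its rank is $2g$ when $n$ is odd and $2g+1$ when $n$ is even. \done

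\medskip
Remark: The monodromy $fT^n$ carries $a^-$ into the interior of $U_1$, and
so to a curve disjoint from $a^-$. The examples are therefore consistent
with [BS]. They show that its hypothesis of large translation distance in
the curve complex cannot be replaced by one of large volume, even if one
asks only that rank equal genus.

\end{document}
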